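\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Gr{{\mathbb G}}
\def\E{{\bf E}}
\def\P{{\bf P}}
\def\one{{\bf 1}}
\def\cO{{\cal O}}
\def\cE{{\cal E}}
\def\F{{\cal F}}
\def\G{{\cal G}}
\def\cH{{\cal H}}
\def\ee{\epsilon}
\def\dd{\delta}
\def\dist{\mathop{\rm dist}}
\def\Cox{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\large\bf PLANES THAT PERCOLATE AT CRITICALITY}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\noindent ABSTRACT:

Scatter unit balls in $\R^3$ at the Poisson intensity that makes the
section by a fixed plane critical. That section has no unbounded component.
Can some other plane through the origin have one? Benjamini and Schramm
proved in 1998 that this happens in $\R^4$. We prove that it happens in
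$\R^3$, even among the planes containing a prescribed line. More generally,
for all $2\le k<d$, at the intensity critical for $k$-dimensional sections
of $\R^d$, there are almost surely $k$-dimensional subspaces that
percolate. They form a set of codimension at most $k/2$.

\section{Introduction}

Fix integers $2\le k<d$. Let $\eta$ be a Poisson process of intensity
$\lambda$ in $\R^d$, and let $\cO$ be the union of the closed unit balls
centered at its points. A {\em plane} will be a $k$-dimensional linear
subspace of $\R^d$. Say that the plane $P$ {\em percolates} if $\cO\cap P$
has an unbounded connected component. Each section $\cO\cap P$ is a copy of
one and the same $k$-dimensional Boolean model, with random radii in
$[0,1]$, so all planes have the same critical intensity
$\lambda_c=\lambda_c(k,d)\in(0,\infty)$. When $k=2$, a fixed plane almost
surely fails to percolate at $\lambda_c$; see \cite{ATT}. But there are
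uncountably many planes, and this leaves a question:
\begin{center}
At intensity $\lambda_c$, is there a plane that percolates?
\end{center}

Benjamini and Schramm \cite{BS} showed that there is one when $k=2$ and
$d=4$. This was the first example of exceptional infinite clusters in
critical planar percolation (see \cite[Section 6]{Ga}), earlier than the
exceptional times of dynamical percolation \cite{SSt,GPS}. In four
dimensions two typical planes meet only at the origin, so far from the
origin they cut different balls and are independent. In three dimensions
any two planes share a line, and with it infinitely many balls. The same
obstacle is present whenever $d<2k$. As far as we know, the question has
remained open in all these cases, including that of ordinary planes in
$\R^3$.

We show that the answer is yes for every $k$ and $d$. Indeed, any
prescribed compact family of planes whose Hausdorff dimension exceeds $k/2$
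almost surely has a member that percolates (Theorem~\ref{th general}). The
family of all planes has dimension $k(d-k)\ge k$, so it always qualifies.
For $k=2$, dimension greater than $1/2$ is enough
(Theorem~\ref{th planar}). Below $\lambda_c$, no plane at all percolates
(Theorem~\ref{th converse}).

\medskip
{\em Remarks:}

\noindent 1. For $k\ge3$ one also expects that a fixed plane does not
percolate at $\lambda_c$. Proofs of the lattice analogue have recently
appeared; see \cite{OA} and the account in \cite{Pei}. We neither use nor
prove this statement for the Boolean model. Our proof for $k\ge 3$ takes
nothing from percolation theory beyond sharpness of the phase transition,
which is why it applies in the dimensions where neither planar nor
mean-field methods are available.

\noindent 2. Our main estimate says that biasing the model in favor of a
large cluster at the origin changes its law in an entire infinite slab by a
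density that stays bounded in $L^2$. For planar crossing events, the small
influence of a neighborhood of a line, or of another sparse set, is studied
in \cite{SSm}, \cite[Section 8.2]{GPS} and \cite{GP}. Here the events have
probability tending to zero, so a relative error bound is needed, and the
dimension is arbitrary.

\medskip
Some notation will make it easier to describe the proofs.
\begin{quote}
{\bf Notation.} Let $\Gr$ be the set of planes, $\pi_P$ the orthogonal
projection onto $P$, and
$$\theta(P,Q)=\|\pi_P-\pi_Q\|=\max\{\dist(x,Q):x\in P,\ |x|=1\}\le1 .$$
Hausdorff dimension in $\Gr$ refers to this metric. Let $B_r$ be the closed
ball of radius $r$ about the origin. For $s<L$, let $A_P(s,L)$ be the event
that a path in $\cO\cap P$ joins $B_s$ to $\partial B_L$. For the coordinate
plane $\R^k$ we omit the subscript and put
$\alpha(s,L)=\alpha_\lambda(s,L)=\P(A(s,L))$.

The nonempty intersections of the balls with a plane are its {\em discs}.
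For Borel $S\subseteq\R^k$, of volume $|S|$, let $\F_S$ be generated by the
discs of $\R^k$ with centers in $S$, and write $f_S=\E(f\mid\F_S)$. By
independence, $(f_S)_{S'}=f_{S\cap S'}$.

A {\em weight} is a nonnegative, square integrable function $f$ of the
discs of $\R^k$ that has mean one and is invariant under orthogonal maps of
$\R^k$. Its value on the discs of a plane $P$ is denoted by $f^P$. With
$T_w=\{x\in\R^k:|x_k|\le w\}$, put
$$U(P,Q)=\E f^Pf^Q,\qquad V(w)=\|f_{T_w}\|_2^2 .$$
\end{quote}

The scheme is taken from Adelman, Burdzy and Pemantle \cite{ABP}, who found
random cylinders missed by Brownian motion in $\R^3$ by means of a second
moment over directions. They bound the normalized correlation of two
directions without knowing the probability for one direction. To do so they
write the covariance of two martingales as an integral of a product of
gradients, and extract from it an inequality with the unknown on both
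sides. We are in the same position when $k\ge3$, since we have no usable
estimate of $\alpha(s,L)$. The product of gradients becomes a product of
martingale increments, supported on the common part of two hyperplanes.
Their one-variable integral inequality is replaced by an inequality indexed
by convex sets of hyperplanes.

Section~2 states the theorems, reduces existence to a bound on $V(w)$, and
proves the converse. Section~3 bounds $V(w)$ when $k=2$. We treat this case
first because crossing estimates give a shorter proof and a better
exponent. Section~4 derives the general theorem from four lemmas. They are
proved by exploring a cluster (Section~5), by martingale inequalities
(Section~6), and by convexity (Section~7). We refer to \cite{MR} for the
FKG and BK inequalities in Boolean models, to \cite{Ma} for energies and
Frostman's lemma, and to \cite{Bu} for martingale inequalities.

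\section{Main results}

Let $\cE\subseteq\Gr$ be the set of planes that percolate. We begin with
two-dimensional planes.

\begin{thm}\label{th planar}
Let $k=2$, $d\ge3$ and $\lambda=\lambda_c$. If $\Gamma\subseteq\Gr$ is
compact and $\dim\Gamma>1/2$, then almost surely
$\dim(\cE\cap\Gamma)\ge\dim\Gamma-1/2$. In particular, a given line through
the origin of $\R^3$ almost surely lies in uncountably many planes that
percolate.
\end{thm}

In the opposite direction we have:

\begin{thm}\label{th converse}
(i) If $\lambda<\lambda_c$, then $\cE$ is almost surely empty.

(ii) If $k=2$ and $\lambda=\lambda_c$, then almost surely
$\dim\cE<\dim\Gr$.
\end{thm}

Thus $3/2\le\dim\cE<2$ for critical planes in $\R^3$. Our general result is
the following.

\begin{thm}\label{th general}
Let $2\le k<d$ and $\lambda=\lambda_c$. If $\Gamma\subseteq\Gr$ is compact
and $\dim\Gamma>k/2$, then almost surely
$$\dim(\cE\cap\Gamma)\ge\dim\Gamma-k/2 .$$
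In particular, $\cE$ is almost surely dense in $\Gr$ and has dimension at
least $k(d-k)-k/2$.
\end{thm}

\noindent{\em Remark on the exponents:} We do not expect $1/2$ or $k/2$ to
be optimal. The proofs treat two planes at distance $\theta$ as though they
agreed throughout a slab of width about $1/\theta$. In reality tilting also
perturbs the discs inside this slab, and we make no use of that.

\medskip
Two known results will be needed. Add to the discs of $\R^k$ a seed
$D_0=B_1\cap\R^k$. Let $N$ be the number of discs joined to $D_0$ by a chain
of intersecting discs, counting $D_0$ itself, and let
$\chi=\chi(\lambda)=\E N$.

\begin{quote}
{\bf Fact A.} If $\lambda<\lambda_c$, then $N$ has an exponential tail and,
for each $s$, $\alpha_\lambda(s,L)$ decays exponentially in $L$. Moreover
$\chi(\lambda)\to\infty$ as $\lambda\uparrow\lambda_c$.

{\bf Fact B.} Let $k=2$ and $\lambda=\lambda_c$. For each $\kappa>0$, the
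probability that $\cO$ crosses $[0,\kappa r]\times[0,r]$ from left to right
is bounded away from zero over $r\ge1$. There is a $c_0>0$ such that
$\alpha(s,L)\le C_sL^{-c_0}$ for every $s$.
\end{quote}

Ziesche \cite[Theorem 3.1]{Zi} proves, for Boolean models with bounded
grains, that the size and radius of the cluster of a typical grain have
exponential tails below $\lambda_c$, and that the mean size is infinite at
$\lambda_c$. A typical disc at the origin lies in $D_0$. With positive
probability it contains the disc of radius $1/2$, finitely many translates
of which cover $B_s\cap\R^k$. Fact~A follows, its last assertion by
monotone convergence. Fact~B is \cite[Theorems 1.1(ii) and 1.3(i)]{ATT},
with the FKG inequality used to pass from the origin to $B_s$.

\begin{lem}\label{lem closed}
The set $\cE_{s,L}=\{P:A_P(s,L)\mbox{ occurs}\}$ is compact, and
$\cE=\bigcup_{s=1}^\infty\bigcap_{L>s}\cE_{s,L}$. For compact $\Gamma$ and
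$b>0$, the event $\{\dim(\cE\cap\Gamma)\ge b\}$ has probability $0$ or $1$.
\end{lem}

\noindent{\sc Proof:} The event $A_P(s,L)$ occurs exactly when there is a
chain of distinct balls centered in $B_{L+1}$ such that the first meets
$P\cap B_s$, the last meets $P\cap\partial B_L$, and consecutive ones have a
common point in $P$. There are finitely many chains, and each works for a
closed set of planes. This proves compactness. The formula for $\cE$ holds
because only finitely many components of $\cO\cap P$ meet $B_s$.

A plane percolates if and only if the intersection graph of its discs has
an infinite component. This graph is locally finite, so adding or removing
finitely many balls does not change $\cE$. Kolmogorov's zero-one law gives
the last assertion. \Cox

\begin{lem}\label{lem slab}
For every weight and all $P\ne Q$, we have $U(P,Q)\le V(2/\theta(P,Q))$.
\end{lem}

\noindent{\sc Proof:} Write $\theta=\theta(P,Q)$ and
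$P^+=\{y\in\R^d:\dist(y,P)\le1\}$. The variable $f^P$ depends only on
$\eta\cap P^+$. Hence $f^P$ and $f^Q$ are conditionally independent given
$\G=\sigma(\eta\cap P^+\cap Q^+)$, and
$$U(P,Q)\le\|\E(f^P\mid\G)\|_2\,\|\E(f^Q\mid\G)\|_2 .$$
The quadratic form $\dist(x,Q)^2$ on $P$ has largest eigenvalue $\theta^2$.
If $e\in P$ is a corresponding unit eigenvector, then
$\dist(x,Q)\ge\theta|x\cdot e|$ for all $x\in P$. For $y\in P^+\cap Q^+$,
the center $x=\pi_Py$ of the corresponding disc in $P$ has
$\dist(x,Q)\le2$, and so $|x\cdot e|\le2/\theta$. Enlarge $\G$ by revealing
all points of $\eta\cap P^+$ that project into this slab. This cannot
decrease the first factor, and it turns that factor into
$V(2/\theta)^{1/2}$. The second factor is handled in the same way. \Cox

\begin{lem}[second moment method]\label{lem 2mm}
Let $\xi>0$ and $C_0<\infty$. Suppose that for every large $L$ there are an
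intensity $\lambda\le\lambda_c$ and a weight $f$ at that intensity such that
\begin{equation}\label{eq goal}
\E f\one_{A(3,L)}\ge1/2\qquad\mbox{and}\qquad
V(w)\le C_0w^\xi\quad\mbox{for all }w\ge2 .
\end{equation}
Then at $\lambda_c$, for every compact $\Gamma$ with $\dim\Gamma>\xi$,
almost surely $\dim(\cE\cap\Gamma)\ge\dim\Gamma-\xi$.
\end{lem}

\noindent{\sc Proof:} For a measure $\sigma$ on $\Gr$ let
$I_b(\sigma)=\iint\theta(P,Q)^{-b}\,d\sigma(P)\,d\sigma(Q)$. Fix
$0<b<\dim\Gamma-\xi$. Frostman's lemma supplies a probability measure $\nu$
on $\Gamma$ with $I_{b+\xi}(\nu)<\infty$. Given $L$, take $\lambda$ and $f$
as in \eqref{eq goal}. Define
$$d\sigma(P)=f^P\one_{A_P(3,L)}\,d\nu(P),$$
and let $m$ be the total mass of $\sigma$. Then $\E m\ge1/2$, while
$\theta\le 1$ and Lemma~\ref{lem slab} give
$$\E m^2\le\E I_b(\sigma)\le2^\xi C_0I_{b+\xi}(\nu)=:C_1 .$$
By the Paley--Zygmund inequality, $\P(m\ge1/4)\ge1/(16C_1)$. By Markov's
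inequality, $\P(I_b(\sigma)>32C_1^2)\le1/(32C_1)$. Therefore the event
$$\{\Gamma\cap\cE_{3,L}\mbox{ carries a probability measure with }
I_b\le512C_1^2\}$$
has probability at least $1/(32C_1)$. It is an increasing event, so the
bound holds at $\lambda_c$ too.

These events decrease with $L$, so with positive probability they all
occur. In that case take a subsequential weak limit of the measures. By
Lemma~\ref{lem closed} it is carried by
$\Gamma\cap\bigcap_L\cE_{3,L}\subseteq\Gamma\cap\cE$, and its energy is
finite by lower semicontinuity. Thus $\dim(\cE\cap\Gamma)\ge b$ with
positive probability, hence almost surely. Let
$b\uparrow\dim\Gamma-\xi$. \Cox

The converse needs only a first moment.

\medskip
\noindent{\sc Proof of Theorem}~\ref{th converse}: Fix $s\ge1$, and let
$L>2s$ and $0<\ee\le1/2$. Suppose that $\theta(P,Q)\le\ee/L$ and that
$A_Q(s,L)$ occurs by way of a path in $B_L$. Projection onto $P$ moves this
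path by at most $\ee$, so the projected path is covered once the radii of
the balls are increased to $1+\ee$. Shrinking space by the factor $1+\ee$,
and noting that $(L-\ee)/(1+\ee)\ge L/2$, we get for each fixed $P$
\begin{equation}\label{eq cover}
\P\big(\cE_{s,L}\mbox{ contains some $Q$ with }\theta(P,Q)\le\ee/L\big)
\le\alpha_{\lambda(1+\ee)^d}(s,L/2).
\end{equation}
Also, $\Gr$ can be covered by $O((L/\ee)^{\dim\Gr})$ balls of radius
$\ee/L$.

For (i), fix $\ee$ with $\lambda(1+\ee)^d<\lambda_c$. By Fact~A and
\eqref{eq cover}, $\P(\cE_{s,L}\ne\emptyset)\to0$ as $L\to\infty$. Now apply
Lemma~\ref{lem closed}.

For (ii), take $\ee=L^{-3}$. The event $A(s,L/2)$ depends on the points in
a region of volume $O(L^2)$. The extra intensity in \eqref{eq cover} puts a
point there with probability $O(L^{-1})$. By Fact~B, the right side of
\eqref{eq cover} is then $O(L^{-c})$ with $c=\min(c_0,1)$. So
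$\bigcap_L\cE_{s,L}$ is covered by balls of radius $L^{-4}$ whose expected
number is $O(L^{4\dim\Gr-c})$. Fatou's lemma shows that its dimension is
almost surely at most $\dim\Gr-c/4$, and $c$ does not depend on $s$. \Cox

\section{Proof of Theorem~\ref{th planar}}

In this section $k=2$, $\lambda=\lambda_c$, $L\ge4$, and balls are taken in
$\R^2$. Constants depend only on $d$. We use the weight
$$f=\one_{A(3,L)}/\alpha(3,L).$$
The first condition in \eqref{eq goal} is then trivial, and the theorem
follows from Lemma~\ref{lem 2mm} and the next estimate.

\begin{lem}\label{lem strip}
$V(w)\le Cw^{1/2}$ for all $w\ge2$.
\end{lem}

\subsection{Estimating $f_{B_r}$}

The following lemma uses standard planar arguments.

\begin{lem}\label{lem ball}
$\|f_{B_r}\|_2^2\le Cr^{1/2}$ for all $r\ge2$.
\end{lem}

\noindent{\sc Proof:} We first check that
\begin{equation}\label{eq arm}
\alpha(3,L)\ge cL^{-1/2}\qquad(L\ge4).
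\end{equation}
A left-right crossing of $[-2L,2L]\times[-L,L]$ yields a chain of distinct
discs, all meeting the rectangle, that runs from the left side to the right
side. One of them meets the vertical axis. It lies in $z+B_3$ for some
$z=(0,j)$ with $j\in\Z$ and $|j|\le L+3$. The discs before it and the discs
after it form two disjoint chains from $z+B_3$ to $z+\partial B_L$. Fact~B
and the BK inequality give $c\le(2L+7)\,\alpha(3,L)^2$, which is
\eqref{eq arm}.

Since $\E f_{B_r}=1$, it suffices to show that $f_{B_r}\le Cr^{1/2}$. Put
$s=r+2$. If $L<2s$, this follows from $f\le1/\alpha(3,L)$ and
\eqref{eq arm}. Suppose that $L\ge2s$. The event $A(s,L)$ contains $A(3,L)$
and is independent of $\F_{B_r}$, so
$f_{B_r}\le\alpha(s,L)/\alpha(3,L)$. By Fact~B and the FKG inequality,
with probability at least $c$ the set $\cO$ contains a circuit around $B_s$
inside $B_{2s}$. Such a circuit, together with $A(3,2s)$ and $A(s,L)$,
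forces $A(3,L)$. Using FKG again,
$$\alpha(3,L)\ge c\,\alpha(3,2s)\,\alpha(s,L).$$
Hence $f_{B_r}\le C/\alpha(3,2s)\le Cr^{1/2}$. \Cox

\subsection{Estimating $V(w)$}

At distance $r$ from the origin there is room for about $r/w$ disjoint
rotated copies of the strip $T_w$. By symmetry each of them accounts for the
same share of the second moment of $f$. Averaging over symmetric copies of
a set in this way is an idea used by Galicza and Pete \cite{GP}. We apply
it to one scale at a time.

\medskip
\noindent{\sc Proof of Lemma}~\ref{lem strip}: Let $r\ge w$ and
$J=\lfloor r/w\rfloor\ge r/(2w)$. For $0\le j<J$ let $T^j$ be the strip
$T_w$ rotated by $j\pi/J$. A point of $T_w\setminus B_r$ makes an angle
less than $\pi w/(2r)$ with the horizontal axis. Consequently
$T^i\cap T^j\subseteq B_r$ when $i\ne j$. Put
$$X_j=f_{T^j\cap B_{2r}}-f_{T^j\cap B_r}.$$
From $\E f_Sf_{S'}=\|f_{S\cap S'}\|_2^2$ we read off that
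$$\E X_iX_j=0\quad(i\ne j),\qquad \E f_{B_{2r}}X_j=\|X_j\|_2^2 .$$
Bessel's inequality gives $\sum_j\|X_j\|_2^2\le\|f_{B_{2r}}\|_2^2$. The
terms of the sum are equal, by rotation invariance, so
Lemma~\ref{lem ball} yields
$$\|f_{T_w\cap B_{2r}}-f_{T_w\cap B_r}\|_2^2\le Cwr^{-1/2}.$$
Along $r=2^iw$, $i\ge0$, the variables $f_{T_w\cap B_r}$ form a martingale
that converges to $f_{T_w}$ in $L^2$. Therefore
$$V(w)\le\|f_{B_w}\|_2^2+C\sum_{i\ge0}w\,(2^iw)^{-1/2}\le Cw^{1/2}.$$
This proves the lemma, and with it Theorem~\ref{th planar}. \Cox

\section{Planes of arbitrary dimension}

From now on $k\ge2$ is arbitrary, $0<\lambda<\lambda_c$, and
$$f=N/\chi .$$
This is a weight by Fact~A. Biasing a subcritical cluster by its size is a
familiar way to approach the incipient infinite cluster \cite{HJ}. The rest
of the paper establishes that for every $\xi>k/2$,
\begin{equation}\label{eq V}
V(w)\le C_\xi w^\xi\qquad(w\ge2),
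\end{equation}
with $C_\xi$ independent of $\lambda$.

The argument of Section~3 needs $\|f_{B_r}\|_2^2$ to grow more slowly than
$r$, and we have no such bound in general. We can show instead that
revealing a set $S$ raises the conditional mean of $f$ to about $|S|^{1/2}$
at most. We then average $f_S$ over slabs $S$ in different directions. A
distant cube affects only the small proportion of slabs that pass through
it, so the average should settle down as the scale grows. The danger is that
these few slabs carry most of the average. To exclude this we bound the
contribution of every convex set of slabs in terms of the contributions of
smaller convex sets. This step is in the spirit of the induction by which
Kim and Vu \cite{KV} prove concentration for polynomials.

Fix $w\ge2$ and put $n=k-1$. Identify $z=(x,y)\in\Z^n\times\Z$ with the cube
$w(z+[0,1)^k)$, and a subset of $\Z^k$ with the union of its cubes. Let
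$I=[0,1]^n$. For $u\in I$, $z\in\Z^k$ and $r\ge1$, define
\begin{align*}
T(u)&=\{(x,y)\in\Z^k:|y-u\cdot x|\le2k\},\\
H(z)&=\{u\in I:z\in T(u)\},\\
\Lambda_r&=\{(x,y)\in\Z^k:|x|_\infty\le r,\ H(x,y)\ne\emptyset\}.
\end{align*}
Each $H(z)$ is compact and convex, and $\#\Lambda_r\le Cr^k$. If the cube
$(x,y)$ comes within distance $w$ of the hyperplane
$\{(v,u\cdot v):v\in\R^n\}$, then $|y-u\cdot x|\le\sqrt k+n\le2k$. Thus
\begin{equation}\label{eq contains}
T(u)\mbox{ contains a rotated copy of }T_w .
\end{equation}
For Borel $K\subseteq I$, of $n$-dimensional volume $|K|$, put
$$Z_r(K)=\int_Kf_{T(u)\cap\Lambda_r}\,du .$$

In the following lemmas $p\ge2$ and $\dd=2k/p$. Constants depend on $p$,
$k$ and $d$ only. In particular they do not depend on $\lambda$, $w$ or
$r$.

\begin{lem}\label{lem root}
For every Borel $S\subseteq\R^k$ of finite volume,
$$\|f_S\|_p\le C(1+|S|)^{1/2}.$$
\end{lem}

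\begin{lem}\label{lem fluct}
For $r\ge1$, Borel $K\subseteq I$ and $S\subseteq\Lambda_r$,
$$\big\|Z_r(K)-\E(Z_r(K)\mid\F_S)\big\|_p^2\le C(wr)^\dd\,\|Z_r(K)\|_p
\max_{z\in\Lambda_r\setminus S}\|Z_r(K\cap H(z))\|_p ,$$
where an empty maximum is zero.
\end{lem}

\begin{lem}\label{lem convex}
(i) If $x\ne0$, then $|H(x,y)|\le C/|x|_\infty$.

(ii) Let $K\subseteq I$ be compact and convex with $|K|>0$, and let
$0<\ee\le1$. For each $u\in I$, at most $C\ee^{-n}/|K|$ of the cubes
$z\in T(u)$ satisfy $|K\cap H(z)|\ge\ee|K|$.
\end{lem}

\begin{lem}\label{lem Z}
For $r\ge1$ and every compact convex $K\subseteq I$,
$$\|Z_r(K)\|_p\le Cw^{k/2}(wr)^{n\dd}\,|K|^{1/2}.$$
\end{lem}

Lemma~\ref{lem root} is proved in Section~5, Lemma~\ref{lem fluct} in
Section~6, and the other two in Section~7. Here is how they give the
theorem.

\medskip
\noindent{\sc Proof of Theorem}~\ref{th general}: Let $\xi>k/2$, and take
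$p$ so large that $(k+1)\dd<\min(1/4,\ \xi-k/2)$. Write $W_r=Z_r(I)$. By
\eqref{eq contains} and rotation invariance, $V(w)\le\|f_{T(u)}\|_2^2$ for
every $u\in I$. As $r\to\infty$, the quantities
$\E ff_{T(u)\cap\Lambda_r}=\|f_{T(u)\cap\Lambda_r}\|_2^2$ increase to
$\|f_{T(u)}\|_2^2$. Integrating over $u$, and using that $W_r$ is
$\F_{\Lambda_r}$-measurable, we obtain
\begin{equation}\label{eq telescope}
V(w)\le\lim_{r\to\infty}\E fW_r
=\E f_{\Lambda_1}W_1+\sum_{r=1,2,4,\ldots}\E f_{\Lambda_{2r}}(W_{2r}-W_r).
\end{equation}

We have $\E(W_{2r}\mid\F_{\Lambda_r})=W_r$, and by
Lemma~\ref{lem convex}(i), $|H(z)|\le C/r$ for
$z\in\Lambda_{2r}\setminus\Lambda_r$. Apply Lemma~\ref{lem fluct} at scale
$2r$ with $K=I$ and $S=\Lambda_r$, and bound both norms on its right side by
Lemma~\ref{lem Z}. The result is
$$\|W_{2r}-W_r\|_p\le Cw^{k/2}(wr)^{k\dd}\,r^{-1/4}.$$
Lemma~\ref{lem Z} also gives $\|W_1\|_p\le Cw^{k/2+k\dd}$.

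Let $p'$ be the exponent conjugate to $p$. Since $\|f_{\Lambda_r}\|_1=1$,
interpolation between $L^1$ and $L^2$, followed by Lemma~\ref{lem root},
gives
$$\|f_{\Lambda_r}\|_{p'}\le\|f_{\Lambda_r}\|_2^{2/p}\le C(wr)^{k/p}
\le C(wr)^\dd .$$
H\"older's inequality in each term of \eqref{eq telescope} now yields
$$V(w)\le Cw^{k/2+(k+1)\dd}\sum_{r=1,2,4,\ldots}r^{(k+1)\dd-1/4}
\le Cw^\xi ,$$
which is \eqref{eq V}.

If $A(3,L)$ fails, all the discs counted by $N$ lie in $B_L$. Hence
$\E N\one_{A(3,L)^c}\le CL^k$ for all $\lambda<\lambda_c$. By Fact~A we can
choose $\lambda<\lambda_c$, depending on $L$, with $\chi\ge2CL^k$, and then
$\E f\one_{A(3,L)}\ge1/2$. So \eqref{eq goal} holds. Apply
Lemma~\ref{lem 2mm} and let $\xi\downarrow k/2$. For the last sentence of
the theorem, let $\Gamma$ run through the closures of a countable base of
balls in $\Gr$. \Cox

\section{Exploring the cluster}

Martingales attached to the exploration of a cluster go back to Aizenman,
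Kesten and Newman \cite{AKN}, and Dewan and Muirhead \cite{DM} combine
exploration with entropy to bound one-arm exponents. The point here is that
the increments of $\E(f\mid\cdot)$ are of order one, however large $\chi$
may be, and that only those made inside $S$ contribute to $f_S$.

\medskip
\noindent{\sc Proof of Lemma}~\ref{lem root}: The discs of $\R^k$ form a
Poisson process on the space of all discs of radius at most one. Call its
intensity measure $\mu$. Since $\lambda<\lambda_c$, the discs centered in a
set of volume $v$ have $\mu$-measure at most $Cv$.

We list the cluster of the seed as $D_0,D_1,\ldots$ by examining sets
$R_1,R_2,\ldots$ of possible discs. Suppose that after $2i$ steps the list
has an entry $D_i$. Consider all possible discs that meet $D_i$ but none of
$D_0,\ldots,D_{i-1}$. Let $R_{2i+1}$ consist of those centered in $S$, and
$R_{2i+2}$ of the others. At step $t$ we reveal the set $\zeta_t$ of discs
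of the process in $R_t$, and append them to the list in lexicographic order
of centers. If there is no entry $D_i$ after $2i$ steps, all later $R_t$ are
empty. The sets $R_t$ are disjoint, so the numbers $\mu_t=\mu(R_t)$ satisfy
\begin{equation}\label{eq mu}
\mu_t\le C,\qquad\sum_{t\ {\rm odd}}\mu_t\le C|S| .
\end{equation}

Let $\G_t$ be generated by the first $t$ steps; then $R_t$ is determined by
$\G_{t-1}$. By the Markov property of the Poisson process (see \cite{LPY}
for general stopping sets), given $\G_t$ the discs outside
$R_1\cup\cdots\cup R_t$ form a Poisson process of intensity $\mu$ there.
Condition on $\G_{t-1}$. For a finite set $\zeta\subseteq R_t$, let
$\Phi_t(\zeta)$ be the mean of $N$ in the configuration made up of the discs
already found, the discs of $\zeta$, and an independent Poisson process
$\eta'$ outside $R_1\cup\cdots\cup R_t$. Let $\overline\Phi_t$ be the
average of $\Phi_t(\zeta)$ over a Poisson process $\zeta$ on $R_t$. Then
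\begin{equation}\label{eq increment}
\Delta_t:=\E(f\mid\G_t)-\E(f\mid\G_{t-1})
=\big(\Phi_t(\zeta_t)-\overline\Phi_t\big)/\chi .
\end{equation}

We claim that
\begin{equation}\label{eq lipschitz}
0\le\Phi_t(\zeta)-\Phi_t(\emptyset)\le\chi\cdot\#\zeta .
\end{equation}
The discs already found belong to the cluster whether or not $\zeta$ is
present. So a disc that joins the cluster because of $\zeta$ is either some
$D\in\zeta$, or is joined to such a $D$ by a chain in $\eta'$. Each $D$ lies
in a translate of $D_0$, and $\eta'$ is dominated by the full process. Hence
the mean number of discs attached to $D$ in this way, $D$ included, is at
most $\chi$. This proves \eqref{eq lipschitz}.

It follows that $|\Delta_t|\le\#\zeta_t+\mu_t$. Given $\G_{t-1}$, the count
$\#\zeta_t$ is Poisson with mean $\mu_t\le C$, so
$$\E(\Delta_t^2\mid\G_{t-1})\le C\mu_t,\qquad
\E(|\Delta_t|^p\mid\G_{t-1})\le C\mu_t .$$
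Let $X_m$ be the sum of the $\Delta_t$ over odd $t\le m$. The
Burkholder--Rosenthal inequality \cite{Bu} and \eqref{eq mu} give
\begin{equation}\label{eq rosenthal}
\E|X_m|^p\le C\,\E\Big(\sum_{t\ {\rm odd}}\E(\Delta_t^2\mid\G_{t-1})
\Big)^{p/2}+C\,\E\sum_{t\ {\rm odd}}|\Delta_t|^p\le C(1+|S|)^{p/2}.
\end{equation}

Now freeze all the discs centered in $S$. The even steps then explore the
independent Poisson process of discs centered outside $S$, and the Markov
property applies to that process. Thus for even $t$, the set $\zeta_t$ is
still Poisson on $R_t$ given $\G_{t-1}\vee\F_S$. By \eqref{eq increment},
$\E(\Delta_t\mid\F_S)=0$ for even $t$. Consequently
$$\E\big(\E(f\mid\G_m)\,\big|\,\F_S\big)=1+\E(X_m\mid\F_S).$$
The exploration eventually finds the whole cluster, so the left side tends
to $f_S$ in $L^1$. The lemma follows from \eqref{eq rosenthal} and Fatou's
lemma. \Cox

\section{Martingale methods}

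We isolate the inequality behind Lemma~\ref{lem fluct}, since it has nothing
to do with percolation. It plays the part of the gradient formula
\cite[Theorem 6.1]{ABP}. The squared increment of an average of martingales
is a double integral of products of their increments. We bound it by the
mass of the martingales that move, times the entropy they produce.

\begin{thm}\label{th mart}
Let $K\subseteq\R^n$ have finite volume. For $u\in K$ let
$(M_j^u)_{0\le j\le J}$ be nonnegative martingales of mean one, jointly
measurable in $u$, with respect to a common filtration $(\cH_j)$. Suppose
there are nonrandom Borel sets $K_1,\ldots,K_J\subseteq K$ such that
$M^u_j=M^u_{j-1}$ unless $u\in K_j$. Let $p\ge2$, and suppose that
$\|1+M_J^u\|_{2p}^2\le\Theta$ for all $u$. Put $Z(K')=\int_{K'}M_J^u\,du$.
Then
$$\big\|Z(K)-\E(Z(K)\mid\cH_0)\big\|_p^2\le
C_p\,J^{1/p}(\log\Theta)\,\|Z(K)\|_p\,\max_j\|Z(K_j)\|_p .$$
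\end{thm}

\noindent{\sc Proof:} Write $Z=Z(K)$, $Z_j=\int_KM_j^u\,du=\E(Z\mid\cH_j)$
and $Z^*=\max_jZ_j$. Set
$$Y_j=\int_{K_j}(1+M^u_{j-1}+M^u_j)\,du,\qquad
a_j=\int_K\frac{(M^u_j-M^u_{j-1})^2}{1+M^u_{j-1}+M^u_j}\,du,$$
and $\Sigma_j=a_1+\cdots+a_j$. By Cauchy--Schwarz,
$(Z_j-Z_{j-1})^2\le Y_ja_j$. Burkholder's square function inequality and
H\"older's inequality give
\begin{equation}\label{eq square}
\|Z_J-Z_0\|_p^2\le C_p\Big\|\sum_j(Z_j-Z_{j-1})^2\Big\|_{p/2}
\le C_p\,\|\max_jY_j\|_p\,\|\Sigma_J\|_p .
\end{equation}
Each $Y_j$ is the sum of $\E Z(K_j)$ and two conditional expectations of
$Z(K_j)$. Hence
\begin{equation}\label{eq max}
\|\max_jY_j\|_p\le J^{1/p}\max_j\|Y_j\|_p\le3J^{1/p}\max_j\|Z(K_j)\|_p .
\end{equation}

To bound $\Sigma_J$, let $\phi(t)=(1+t)\log(1+t)$. Since
$\phi''(t)=1/(1+t)$, Taylor's theorem gives, for $s,t\ge0$,
$$\frac{(t-s)^2}{1+s+t}\le2\big[\phi(t)-\phi(s)-\phi'(s)(t-s)\big].$$
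Use this with $s=M^u_{i-1}$ and $t=M^u_i$, and sum over $i>j$. The linear
terms have conditional mean zero given $\cH_j$, the other terms telescope,
and $\phi\ge0$. In addition, $a_j\le Z_{j-1}+Z_j\le2Z^*$. Altogether,
\begin{equation}\label{eq potential}
\E\Big(\sum_{i\ge j}a_i\,\Big|\,\cH_j\Big)\le\E(\Psi\mid\cH_j),
\qquad\mbox{where }\ \Psi=2Z^*+2\int_K\phi(M_J^u)\,du .
\end{equation}
We now use an argument of Garsia \cite{Gar}. Pathwise,
$$\Sigma_J^p\le p\sum_ia_i\Sigma_i^{p-1}
=p\sum_j\big(\Sigma_j^{p-1}-\Sigma_{j-1}^{p-1}\big)\sum_{i\ge j}a_i .$$
The factor in parentheses is nonnegative and $\cH_j$-measurable, so
\eqref{eq potential} gives $\E\Sigma_J^p\le p\,\E\,\Sigma_J^{p-1}\Psi$.
Since $\Sigma_J\le2JZ^*$ belongs to $L^p$, H\"older's inequality yields
$\|\Sigma_J\|_p\le p\|\Psi\|_p$.

Finally, $\phi(t)\le(1+t)\log\Theta+(1+t)^2/\Theta$. Note that $\Theta\ge4$
and that $|K|=\E Z\le\|Z\|_p$. By Minkowski's inequality,
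$$\Big\|\int_K\phi(M_J^u)\,du\Big\|_p\le(|K|+\|Z\|_p)\log\Theta+|K|
\le3(\log\Theta)\|Z\|_p .$$
Doob's inequality gives $\|Z^*\|_p\le2\|Z\|_p$. Thus
$\|\Sigma_J\|_p\le10p(\log\Theta)\|Z\|_p$. Insert this and \eqref{eq max}
into \eqref{eq square}. \Cox

\noindent{\sc Proof of Lemma}~\ref{lem fluct}: We may assume that
$S\ne\Lambda_r$. Enumerate $\Lambda_r\setminus S$ as $z_1,\ldots,z_J$, and
let $S_j=S\cup\{z_1,\ldots,z_j\}$. Apply Theorem~\ref{th mart} with
$$\cH_j=\F_{S_j},\qquad M_j^u=f_{T(u)\cap S_j},\qquad K_j=K\cap H(z_j).$$
These are martingales because $M_j^u=\E(f_{T(u)}\mid\F_{S_j})$, and $M^u$
can change at step $j$ only if $z_j\in T(u)$. We have $J\le Cr^k$, and
Lemma~\ref{lem root} with exponent $2p$ allows $\Theta=C(wr)^k$. Hence
$J^{1/p}\log\Theta\le C(wr)^{2k/p}=C(wr)^\dd$. \Cox

\section{Bounds for convex sets}

\noindent{\sc Proof of Lemma}~\ref{lem convex}: Let $K\subseteq I$ be
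compact and convex with $|K|>0$, and define
$$h(x)=\max\{(u-v)\cdot x:u,v\in K\},\qquad x\in\R^n .$$
This is a norm, and its unit ball is the polar body $(K-K)^\circ$.

For $x\ne0$, let $\sigma$ be the largest $(n-1)$-dimensional volume of a
section of $K$ perpendicular to $x$; when $n=1$ take $\sigma=1$. The body
$K$ contains the two cones over this section with apexes at points where
$u\cdot x$ is greatest and least. Their heights add up to $h(x)/|x|$, so
$|K|\ge\sigma h(x)/(n|x|)$. On the other hand, $H(x,y)$ lies in a slab of
thickness $4k/|x|$ perpendicular to $x$. Therefore
\begin{equation}\label{eq slice}
|K\cap H(x,y)|\le\frac{4k\sigma}{|x|}\le\frac{4kn\,|K|}{h(x)} .
\end{equation}
For $K=I$ we have $h(x)\ge|x|_\infty$, which proves (i).

For (ii), suppose that $|K\cap H(x,y)|\ge\ee|K|$. Then $h(x)\le4kn/\ee$, by
\eqref{eq slice} if $x\ne0$ and trivially otherwise. Since $K\subseteq I$,
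we have $h\le n$ on $[0,1)^n$. So the unit cube $x+[0,1)^n$ lies in
$\{h\le5kn/\ee\}$. The number of possible $x\in\Z^n$ is thus at most
$$(5kn/\ee)^n\,|(K-K)^\circ|\le C\ee^{-n}/|K-K|\le C\ee^{-n}/|K| .$$
Here we used the Blaschke--Santal\'o inequality: the product of the volumes
of a symmetric convex body and its polar is at most the squared volume of
the Euclidean unit ball. Each $x$ occurs in at most $4k+1$ elements $(x,y)$
of $T(u)$, and (ii) follows. \Cox

\noindent{\sc Proof of Lemma}~\ref{lem Z}: Fix $r$, and let
$$\beta=\sup_K\ \|Z_r(K)\|_p\,/\,|K|^{1/2},$$
the supremum being over compact convex $K\subseteq I$ of positive volume.
(Sets of volume zero have $Z_r(K)=0$.) By Lemma~\ref{lem root},
$\|Z_r(K)\|_p\le C(wr)^{k/2}|K|$, so $\beta$ is finite. We derive an
inequality with $\beta$ on both sides.

Take such a $K$ and a number $\ee\in(0,1]$, and let
$$S=\{z\in\Lambda_r:|K\cap H(z)|\ge\ee|K|\}.$$
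By Lemma~\ref{lem convex}(ii), for each $u$ the cubes of $T(u)\cap S$ have
total volume at most $Cw^k\ee^{-n}/|K|$. Lemma~\ref{lem root} then gives
$$\big\|\E(Z_r(K)\mid\F_S)\big\|_p\le\int_K\|f_{T(u)\cap S}\|_p\,du
\le Cw^{k/2}\ee^{-n/2}|K|^{1/2}.$$
For $z\in\Lambda_r\setminus S$, the set $K\cap H(z)$ is compact and convex,
with volume less than $\ee|K|$. So Lemma~\ref{lem fluct} and the definition
of $\beta$ give
$$\big\|Z_r(K)-\E(Z_r(K)\mid\F_S)\big\|_p^2\le
C(wr)^\dd\cdot\beta|K|^{1/2}\cdot\beta(\ee|K|)^{1/2}.$$
Take the square root, add the previous bound, divide by $|K|^{1/2}$, and
take the supremum over $K$. For some constant $C_2\ge1$ this gives
$$\beta\le Cw^{k/2}\ee^{-n/2}+C_2(wr)^{\dd/2}\ee^{1/4}\beta .$$
With $\ee=(2C_2)^{-4}(wr)^{-2\dd}$ the last term equals $\beta/2$. Since
$\beta$ is finite, we conclude that $\beta\le Cw^{k/2}(wr)^{n\dd}$. \Cox

\end{document}
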